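# The mean dimension of every full shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tsukamoto computed the mean dimension of the full shift over a finite-dimensional compact metric space, and asked whether it is infinite for every infinite-dimensional alphabet. We compute it for all compact metric alphabets: his theorem holds in general once covering dimension is replaced by complex cobordism dimension. We also answer his question in the negative, by constructing an infinite-dimensional alphabet whose full shift has mean dimension one.

## 1. Introduction

A *compactum* is a nonempty compact metrizable space. Write $\mu(K)$ for the mean dimension of the full shift $K^{\mathbb Z}$. For a spectrum $E$, let $E^*$ be the associated Čech cohomology theory and put
$$\dim_E K=\sup\{q: E^q(K,A)\neq0\text{ for some closed }A\subset K\}.$$
For $E=HG$ this is the usual cohomological dimension $\dim_GK$. Put
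$$d(K)=\sup_F\dim_FK,$$
where $F$ ranges over the prime fields $\mathbb Q$ and $\mathbb F_p$.

### Previous results

Lindenstrauss and Weiss [LW] proved $\mu(K)\le\dim K$, with equality for cubes. For **finite-dimensional** $K$, Tsukamoto [Ts, Theorem 1.1] proved that $\mu(K)=\dim K$ if $\dim K^2=2\dim K$, and $\mu(K)=\dim K-1$ otherwise. Jin and Qiao extended this computation to sofic groups, still for finite-dimensional alphabets [JQ1]. For arbitrary alphabets, they showed that the sofic mean dimension of a full shift depends only on the alphabet [JQ2].

For infinite-dimensional $K$, Tsukamoto's method gives only $\mu(K)\ge d(K)$, and $d(K)$ can be finite [Dr, §7], [DW]. He asked whether $\dim K=\infty$ implies $\mu(K)=\infty$ [Ts, Problem 1.3]. I know of no earlier solution.

### New results

Let $\mathbb S$ be the sphere spectrum, $MU$ complex cobordism, and $k(n)$ connective Morava K-theory at a prime $p$.

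**Theorem A.** *Let $K$ be any compactum and let $m=\dim_{MU}K$.*

1. *If $m=\infty$, then $\mu(K)=\infty$.*
2. *If $m<\infty$, then $m=\dim_{\mathbb Z}K$ and $\mu(K)=d(K)$. Moreover, exactly one of the following holds:*
   - *$\dim_{MU}K^2=2m$ and $\mu(K)=m$;*
   - *$\dim_{MU}K^2=2m-1$ and $\mu(K)=m-1$.*
3. *In all cases $\mu(K)=\sup_E\dim_EK$, where $E$ ranges over $H\mathbb Q$, $H\mathbb F_p$ and $k(n)$, for all primes $p$ and all $n\ge1$.*

*In particular, the mean dimension of a full shift is always an integer or $\infty$.*

Since $\dim_{MU}K\le\dim K$, and $\dim_{\mathbb Z}K=\dim K$ for finite-dimensional $K$, part 2 contains Tsukamoto's theorem.

**Theorem B.** *For every integer $e\ge1$ there is an infinite-dimensional compactum $K$ with $\mu(K)=e$.*

Both theorems hold unchanged for $K^G$, where $G$ is any countably infinite amenable group (Remark 3.2).

The proof attaches a stable homotopy class to the problem of pushing a map into a skeleton (§4). Section 5 uses this class to prove $\mu\le\dim_{MU}$. Section 6 proves that finite mean dimension forces $\dim_{MU}\le\dim_{\mathbb Z}$. The construction in §8 follows the method of Dranishnikov, Dydak–Walsh and Levin [Dr, DW, Le], combined with an observation of McGibbon [Mc].

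Complex cobordism also appears in recent work on mean dimension and the radius of comparison. I know the preprints [O1, O2] only through their citation in [RC]. The title of [O2] suggests an overlap with the compression argument of §5, and I claim no priority for that step.

## 2. Conventions and quoted results

We work in the $\infty$-category of spectra, so limits and colimits of spectra are homotopy limits and colimits. The smash product is written $\otimes$. A spectrum is *$a$-connective* if $\pi_i=0$ for $i<a$.

Let $\underline E_q$ be a CW model of $\Omega^\infty\Sigma^qE$. The Čech group $E^q(K,A)$ is the set of homotopy classes of maps $(K,A)\to(\underline E_q,*)$. It turns inverse limits of compact pairs into direct limits, and every class is pulled back from a finite simplicial pair.

Write $(K,A)$ as the inverse limit of a sequence of compact polyhedral pairs $(X_j,A_j)$. Let $\mathbb D(K,A)$ be the colimit of the Spanier–Whitehead duals of the $X_j/A_j$. Then, for every $E$,
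$$E^q(K,A)=\pi_{-q}\big(E\otimes\mathbb D(K,A)\big).\tag{2.1}$$
Consequently
$$\dim_{\mathbb Z}K\le\dim_{MU}K\le\dim_{\mathbb S}K.\tag{2.2}$$
The first inequality holds because $H\mathbb Z\otimes\mathbb D$ is a retract of $H\mathbb Z\otimes MU\otimes\mathbb D$. The second holds because $MU$ is connective.

We use the following published results.

**(Q1) Cohomological dimension** [Dr, §§1–3]. For every compactum $K$ and field $F$,
$$d(K)\le\dim_{\mathbb Z}K\le d(K)+1,\qquad \dim_FK^n=n\dim_FK,\qquad \dim_{\mathbb Z}K^2\le2\dim_{\mathbb Z}K.$$
If $\dim K<\infty$, then $\dim K=\dim_{\mathbb Z}K$.

**(Q2) Morava K-theory** [Ra, St]. The spectrum $k(n)$ is a ring spectrum with coefficients $\mathbb F_p[v]$, where $|v|=2p^n-2$. Its external products are $\mathbb F_p[v]$-bilinear, and the cofibre of $v$ is $H\mathbb F_p$. The theory $K(n)=v^{-1}k(n)$ has Künneth isomorphisms over the graded field $\mathbb F_p[v^{\pm1}]$.

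**(Q3) Bousfield classes** [Ra, Theorem 2.1]. A spectrum that is acyclic for $H\mathbb Q$, $H\mathbb F_p$ and $K(1),\dots,K(i)$ is acyclic for $BP\langle i\rangle$.

**(Q4) Wilson's splitting** [Wi, Theorem 5.4]. For $0<q<2(1+p+\dots+p^n)$ there is a pointed equivalence
$$\underline{BP}_q\simeq\underline{BP\langle n\rangle}_q\times\prod_{i>n}\underline{BP\langle i\rangle}_{q+2(p^i-1)}.$$
We also use Quillen's splitting of $MU_{(p)}$ as a sum of nonnegative suspensions of $BP$.

**(Q5) The vanishing curve.** This is the Hopkins–Smith form of the nilpotence theorem [DHS]; see [Ma, Theorem 3.30] and [BHS, Appendix B]. For each prime $p$ there is a function $\phi_p(L)=o(L)$ with the following property. If $Y$ is a connective $p$-local spectrum and $i<L$, then every element of $\pi_iY$ of $BP$-Adams filtration at least $\phi_p(L)$ is zero.

**(Q6) Miller's theorem** [Mi]. If $G$ is a locally finite group and $M$ is a connected finite complex, then the pointed mapping space $\mathrm{Map}_*(BG,M)$ is weakly contractible.

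**(Q7) The Barratt–Priddy–Quillen theorem** [BaP]. There is an integral homology equivalence from $B\Sigma_\infty$ to the base component of $\Omega^\infty\mathbb S$.

## 3. Widths of maps

A *complex* is a finite polytopal complex. Its cells are nonempty closed convex polytopes, and products carry the product cell structure. For a cell $\sigma$ and $r\ge0$, the skeleton $\sigma^{(r)}$ is $(r-1)$-connected. The quotient $\sigma/\sigma^{(r)}$ is homotopy equivalent to a finite, possibly empty, wedge of $(r+1)$-spheres.

Let $f:X\to P$ be a map from a compactum to a complex, and put $X_\sigma=f^{-1}(\sigma)$. A map $g:X\to P$ is *carried by $f$* if $g(X_\sigma)\subset\sigma$ for all cells $\sigma$. In that case the straight-line homotopy joins $f$ to $g$ through maps carried by $f$.

Let $w(f)$ be the least $r$ such that some map carried by $f$ has image in $P^{(r)}$. Clearly $w(f\circ h)\le w(f)$ and $w(f\times f')\le w(f)+w(f')$. Writing $f^n$ for the Cartesian power, we may therefore define
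$$w_\infty(f)=\lim_{n\to\infty} w(f^n)/n.$$

**Lemma 3.1.** *We have $\mu(K)=\sup_fw_\infty(f)$, where $f$ ranges over maps from $K$ to finite simplicial complexes.*

*Proof.* Let $D(\alpha)$ be the least order of an open refinement of a finite open cover $\alpha$, as in [LW]. Every open cover of $K^{\mathbb Z}$ is refined by a cylinder cover $\alpha^{[-l,l]}$, with $\alpha$ a finite open cover of $K$. The join of $n$ consecutive translates of this cover is equivalent to the pullback of $\alpha^{n+2l}$ along a coordinate projection. That projection has a section, so
$$\mu(K)=\sup_\alpha\lim_nD(\alpha^n)/n.\tag{3.1}$$

Given $f:K\to P$, let $\alpha_f$ consist of the preimages of the open stars of vertices. Canonical maps to nerves show that every $\alpha$ is refined by some $\alpha_f$. It suffices to prove $D(\alpha_f^n)=w(f^n)$. Note that $\alpha_f^n$ consists of the preimages under $f^n$ of the open stars of vertices of $P^n$.

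Suppose $g$ is carried by $f^n$, and let $z$ be a vertex of the smallest cell containing a point $y$. Then $f^n$ maps $g^{-1}(y)$ into the open star of $z$. Thus every fibre of $g$ lies in a member of $\alpha_f^n$. This gives $D(\alpha_f^n)\le w(f^n)$ by [LW, §2].

Conversely, let $\beta$ be a finite open refinement of $\alpha_f^n$ of order $r$. For each $B\in\beta$ choose a vertex $z_B$ whose open star contains $f^n(B)$. For a simplex $s$ of the nerve of $\beta$, the vertices $z_B$ with $B\in s$ lie in a common cell. Let $c(s)$ be the smallest such cell.

By induction on skeleta, map the nerve to $P^n$ so that each $j$-simplex $s$ goes into the $(j-1)$-connected space $c(s)^{(j)}$. Composing with a canonical map from $K^n$ to the nerve gives a map into $(P^n)^{(r)}$ carried by $f^n$. ∎

**Remark 3.2.** Let $G$ be a countably infinite amenable group. Joining translates of a cylinder cover over a Følner set $F$ gives a cylinder cover on $(1+o(1))|F|$ coordinates. Hence the mean dimension of $K^G$ is also the right side of (3.1).

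The next argument is Tsukamoto's [Ts, Lemma 3.1].

**Lemma 3.3.** $\mu(K)\ge d(K)$.

*Proof.* Let $0\ne y\in H^q(K,A;F)$ be pulled back along a map $f:(K,A)\to(P,P_0)$ to a finite simplicial pair. By the Künneth formula, $y^{\times n}\ne0$. Maps carried by $f^n$ are homotopic to $f^n$ as maps of pairs $(K,A)^n\to(P,P_0)^n$. Hence $w(f^n)\ge qn$. ∎

**Lemma 3.4.** *Let $Z_1\supset Z_2\supset\cdots$ be compacta with intersection $X$, and let $h:Z_1\to R$ be a map to a complex. Then $w(h|Z_j)=w(h|X)$ for large $j$.*

*Proof.* Let $s=w(h|X)$ and let $g:X\to R^{(s)}$ be carried by $h|X$. We extend $g$ over the preimages of the cells $\sigma$ of $R$, in order of dimension.

At the step for $\sigma$, the map is already defined on $(X\cap h^{-1}\sigma)\cup(Z_j\cap h^{-1}\partial\sigma)$ for some $j$. It takes this set into the ANR $\sigma^{(s)}$, so it extends to a neighbourhood in $Z_j\cap h^{-1}\sigma$. That neighbourhood contains $Z_{j'}\cap h^{-1}\sigma$ for large $j'$. After finitely many steps we obtain $w(h|Z_j)\le s$ for large $j$. The reverse inequality follows by restriction. ∎

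**Polyhedral approximations.** Given $f:K\to P$, embed $K$ in $P\times[0,1]^{\mathbb N}$ with first coordinate $f$. Choose compact polyhedra $Q_j\subset P\times[0,1]^j$ such that the cylinders
$$Z_j=Q_j\times\prod_{i>j}[0,1]$$
decrease to $K$. Write $\pi_j:Q_j\to P$, $h_j:K\to Q_j$ and $h_{ji}:Q_j\to Q_i$ for the projections. Then $f=\pi_jh_j$ and $K=\varprojlim Q_j$. The same limit statement holds for the preimages of any subcomplex of $P$. We fix such a choice for each $f$.

## 4. The stable obstruction

A *$P$-complex* is a finite CW complex $X$ with subcomplexes $X_\sigma$, indexed by the cells of $P$, subject to one condition: each cell $e$ of $X$ has a *carrier* $\sigma(e)$ such that $e\subset X_\sigma$ if and only if $\sigma(e)\subset\sigma$.

The diagram $X_\bullet$ is then built by attaching one free cell at $\sigma(e)$ for each $e$. In particular it is projectively cofibrant. Each $Q_j$ is a $P$-complex once it is triangulated so that all the sets $\pi_j^{-1}(\sigma)$ are subcomplexes.

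A *diagram on $P$* is a covariant functor from the poset of cells of $P$ to spectra. For such a diagram $T$, let
$$\Gamma(X;T)=\mathrm{map}(\Sigma^\infty_+X_\bullet,T)$$
be the mapping spectrum in the category of diagrams. It is exact in $T$. It has a finite filtration with one quotient $\Sigma^{-\dim e}T(\sigma(e))$ for each cell $e$. Induction over cells gives:

- **(Γ1)** If all values of $T$ are $a$-connective, then $\Gamma(X;T)$ is $(a-\dim X)$-connective.
- **(Γ2)** $E\otimes\Gamma(X;T)\simeq\Gamma(X;E\otimes T)$ for every spectrum $E$.
- **(Γ3)** The external product $\Gamma(X;T)\otimes\Gamma(X';T')\to\Gamma(X\times X';T\boxtimes T')$ is an equivalence. Here $(T\boxtimes T')(\sigma\times\sigma')=T(\sigma)\otimes T'(\sigma')$.

For $r\ge0$ define diagrams
$$\mathbf 1(\sigma)=\Sigma^\infty_+\sigma\simeq\mathbb S,\qquad L_r(\sigma)=\Sigma^\infty_+\sigma^{(r)},\qquad T_r=\mathrm{cofib}(L_r\to\mathbf 1).$$
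The maps $X_\sigma\to *$ define a class $1\in\pi_0\Gamma(X;\mathbf 1)$. Let
$$o_r(X)\in\pi_0\Gamma(X;T_r)$$
be its image. This class vanishes exactly when $1$ lifts to $\Gamma(X;L_r)$.

For $f:K\to P$, put $\Gamma(f;T)=\operatorname{colim}_j\Gamma(Q_j;T)$. The classes $o_r(Q_j)$ define a class $o_r(f)\in\pi_0\Gamma(f;T_r)$.

**Lemma 4.1.** *If $\dim_EK\le r$, then $E_t\Gamma(f;T_r)=0$ for all $f$ and all $t\le0$.*

*Proof.* The diagram $T_r$ has a finite filtration whose quotients are each concentrated at a single cell $\sigma$, with value $T_r(\sigma)$. Applying $\Gamma(Q_j;-)$ to such a quotient gives the spectrum of pointed maps from $\pi_j^{-1}\sigma/\pi_j^{-1}\partial\sigma$ to $T_r(\sigma)$.

The spectrum $T_r(\sigma)$ is a finite sum of $(r+1)$-spheres. So $E_t$ of the colimit over $j$ is a sum of copies of $E^q(f^{-1}\sigma,f^{-1}\partial\sigma)$, with $q=r+1-t>r$. These groups vanish, by the exact sequence
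$$E^q(K,A)\to E^q(B,A)\to E^{q+1}(K,B)$$
for closed sets $A\subset B\subset K$. ∎

**Lemma 4.2.** *Let $E$ be a connective ring spectrum. Suppose that $o_r(f)$ has zero image in $E_0\Gamma(f;T_r)$ for every map $f$ from $K$ to a finite simplicial complex. Then $\dim_EK\le r$.*

*Proof.* Let $q>r$. Write a class in $E^q(K,A)$ as $f^*y$, with $f:(K,A)\to(P,P_0)$ and $y\in E^q(P,P_0)$. By (Γ2), there is $Q=Q_j$ such that $\Sigma^\infty_+Q_\bullet\to E\otimes\mathbf 1$ lifts to $E\otimes L_r$.

Take colimits over the cells of $P_0$ and of $P$, and pass to cofibres. This shows that the composite
$$\Sigma^\infty(Q/\pi_j^{-1}P_0)\to\Sigma^\infty(P/P_0)\to E\otimes(P/P_0)$$
factors through $E\otimes(P^{(r)}/P_0^{(r)})$.

Using the multiplication of $E$, the class $y$ extends to a map $E\otimes(P/P_0)\to\Sigma^qE$. Its restriction to $E\otimes(P^{(r)}/P_0^{(r)})$ is null, because $E^q(P^{(r)},P_0^{(r)})=0$. Hence $\pi_j^*y=0$, and so $f^*y=0$. ∎

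The diagonal of $X_\bullet$ gives internal products $\Gamma(X;T)\otimes\Gamma(X;T')\to\Gamma(X;T\otimes T')$, where $T\otimes T'$ is formed cell by cell. These pass to $\Gamma(f;-)$.

**Lemma 4.3.** *There is a map $T_r\otimes T_r\to T_{2r+1}$ that takes $o_r(f)\cdot o_r(f)$ to $o_{2r+1}(f)$.*

*Proof.* The fibre $J$ of $\mathbf 1=\mathbf 1\otimes\mathbf 1\to T_r\otimes T_r$ is the pushout of $L_r\leftarrow L_r\otimes L_r\to L_r$.

The spaces $\sigma^{(r)}\times\sigma^{(r)}$ form a $P$-complex of dimension at most $2r$: the carrier of $\tau\times\tau'$ is the smallest cell containing $\tau\cup\tau'$. Hence $J$ is built from free cells of dimension at most $2r+1$.

The values of $T_{2r+1}$ are $(2r+2)$-connective, so every map $J\to T_{2r+1}$ is null. Therefore $\mathbf 1\to T_{2r+1}$ factors through $\mathbf 1\to T_r\otimes T_r$. ∎

## 5. The upper bound

We first show that, for high Cartesian powers, the stable obstruction is the only one that matters.

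**Lemma 5.1.** *Let $\pi:Q\to P$ be a map for which the sets $Q_\sigma=\pi^{-1}\sigma$ make $Q$ a $P$-complex. If $o_r(Q)=0$, then $w(\pi^n)\le rn+\dim Q+2$ for all $n$. In particular $w_\infty(\pi)\le r$.*

*Proof.* *Step 1.* Let $X$ be a $P'$-complex with $o_a(X)=0$, where $a\ge2$ and $\dim X\le2a-1$. We claim that there is a map $g:X\to P'$ with $g(X_\sigma)\subset\sigma^{(a)}$ for all $\sigma$.

Let $Y_\sigma$ be the homotopy fibre over $1$ of $\Omega^\infty\Sigma^\infty_+\sigma^{(a)}\to\Omega^\infty\mathbb S$. By adjunction, a lift of $1$ to $\Gamma(X;L_a)$ gives a map of diagrams $X_\bullet\to Y_\bullet$.

There is a natural map $\sigma^{(a)}\to Y_\sigma$. After choosing a base point it becomes the stabilization map $\sigma^{(a)}\to\Omega^\infty\Sigma^\infty\sigma^{(a)}$, which is $(2a-1)$-connected by Freudenthal's theorem. So $X_\bullet\to Y_\bullet$ lifts up to homotopy, one free cell at a time, to the diagram $\sigma\mapsto\sigma^{(a)}$. Since $X_\bullet$ is cofibrant, the lift is represented by strictly compatible maps $X_\sigma\to\sigma^{(a)}$. These glue to give $g$.

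*Step 2.* We induct on $n$, the case $n=0$ being trivial. Put $s=rn+\dim Q+2$ and $R=(P^n)^{(s)}$, and let $g_n:Q^n\to R$ be carried by $\pi^n$.

Regard $R$ as an $R$-complex. On $R$ we have $L_s=\mathbf 1$. The external product and the natural map $L_r\boxtimes L_s\to L_{r+s}$ therefore give $o_{r+s}(Q\times R)=0$ over $P\times R$. Moreover
$$\dim(Q\times R)\le\dim Q+s\le2(r+s)-1.$$
Step 1 gives $g:Q\times R\to(P\times R)^{(r+s)}$ carried by $\pi\times\mathrm{id}_R$. Then $g\circ(\mathrm{id}_Q\times g_n)$ is carried by $\pi^{n+1}$ and has image in $(P^{n+1})^{(r+s)}$. ∎

Call a map of spectra *$MU$-null* if it becomes null after tensoring with $MU$.

**Lemma 5.2.** *Fix an integer $c\ge0$ and a real number $\delta>0$. The following holds for all sufficiently large $N$. If $C_0\to\cdots\to C_t$ are $MU$-null maps, $t\ge\delta N$, and $C_t$ is $(-cN)$-connective, then $\pi_0C_0\to\pi_0C_t$ is zero.*

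*Proof.* It suffices to check this after localizing at each prime $p$, with a threshold for $N$ that is independent of $p$. Let $I$ be the fibre of $\mathbb S_{(p)}\to BP$. It is $(2p-3)$-connective. Elements of the image have $BP$-Adams filtration at least $t$; that is, they lift to $I^{\otimes t}\otimes C_t$.

If $(2p-3)\delta>c$, this last spectrum has $\pi_0=0$ for every $N\ge1$. For each of the finitely many remaining primes, apply (Q5) to $\pi_{cN}$ of $\Sigma^{cN}(C_t)_{(p)}$. ∎

**Lemma 5.3.** *Let $Q$ be a $P$-complex and let $b=\dim P$. Suppose $o_r(Q)$ has zero image in $MU_0\Gamma(Q;T_r)$. Then for every $\delta>0$ and all sufficiently large $N$,*
$$o_{rN+b\lceil\delta N\rceil}(Q^N)=0.$$

*Proof.* We use filtered spectra $G_0\to G_1\to\cdots$ with the Day convolution
$$(G\otimes G')_t=\operatorname*{colim}_{i+j\le t}G_i\otimes G'_j.$$
The unit $U$ is the constant filtered spectrum $\mathbb S$.

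Let $W$ be the fibre of $o_r(Q):\mathbb S\to\Gamma(Q;T_r)$. It is $(-c)$-connective for some integer $c\ge0$. Let $G$ be the filtered spectrum $W\to\mathbb S=\mathbb S=\cdots$, with its evident map $G\to U$.

By the definition of $W$, there are compatible maps $G_j\to\Gamma(Q;L_{r+bj})$ lying over $1:\mathbb S\to\Gamma(Q;\mathbf 1)$. Here $L_{r+bj}=\mathbf 1$ for $j\ge1$. External products and inclusions of skeleta then give commutative squares
$$\begin{array}{ccc}(G^{\otimes N})_t&\longrightarrow&\Gamma(Q^N;L_{rN+bt})\\ \downarrow&&\downarrow\\ \mathbb S&\xrightarrow{\ 1\ }&\Gamma(Q^N;\mathbf 1).\end{array}$$
Let $C_t$ be the cofibre of the left vertical map. It is $(-cN)$-connective, and $o_{rN+bt}(Q^N)$ factors through
$$\mathbb S\to C_0\to C_1\to\cdots\to C_t.$$
By Lemma 5.2, it remains to show that each map $C_{i-1}\to C_i$ is $MU$-null.

By hypothesis, $MU\otimes W\to MU$ has an $MU$-linear section. So in filtered $MU$-modules
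$$MU\otimes G\simeq(MU\otimes U)\oplus H,$$
where $H_j=0$ for $j\ge1$ and the map to $MU\otimes U$ is the projection. Expanding the $N$-th power shows that $MU\otimes C_\bullet$ is a finite sum of objects $\Sigma H^{\otimes l}$ with $l\ge1$, the tensor products being over $MU$.

Define $H(1)$ by $H(1)_j=H_{j-1}$ and $H(1)_0=0$. The structure maps of $H$ form a morphism $\tau_H:H(1)\to H$. This morphism is null, because the shift is left adjoint to the functor $H\mapsto(H_{j+1})_{j\ge0}$, and that functor kills $H$. For any $H'$ we have $\tau_{H\otimes H'}=\tau_H\otimes\mathrm{id}$. Hence all structure maps of $H^{\otimes l}$ are null, as required. ∎

**Proposition 5.4.** $\mu(K)\le\dim_{MU}K$.

*Proof.* Let $r=\dim_{MU}K<\infty$ and let $f:K\to P$. By Lemma 4.1, some $Q_j$ satisfies the hypothesis of Lemma 5.3. Applying Lemma 5.1 to $\pi_j^N$ gives, for large $N$,
$$Nw_\infty(f)\le Nw_\infty(\pi_j)=w_\infty(\pi_j^N)\le rN+b\lceil\delta N\rceil.$$
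Divide by $N$, let $N\to\infty$ and then $\delta\to0$, and apply Lemma 3.1. ∎

## 6. Consequences of finite mean dimension

**Proposition 6.1.** *If $\mu(K)<\infty$, then $\dim_{k(n)}K\le\dim_{\mathbb F_p}K$ for every prime $p$ and every $n\ge1$.*

*Proof.* Write $k=k(n)$ and $r=\dim_{\mathbb F_p}K$, which is finite by Lemma 3.3. Fix $f:K\to P$, and let $o\in k_0\Gamma(f;T_r)$ be the image of $o_r(f)$.

*Step 1: $o$ is divisible by every power of $v$.* By Lemma 4.1, $(H\mathbb F_p)_t\Gamma(f;T_r)=0$ for $t\le0$. Since the cofibre of $v$ is $H\mathbb F_p$, multiplication by $v$ maps onto $k_t\Gamma(f;T_r)$ for all $t\le0$.

*Step 2: $o$ is killed by a power of $v$.* Write $o=v^ay$, where $q=a|v|>\mu(K)$. Represent $y$ by a class $y_i\in k_{-q}\Gamma(Q_i;T_r)$, and triangulate $Q_i$ as a $P$-complex.

By Lemma 3.1 applied to $h_i:K\to Q_i$, there is $N$ with $s=w(h_i^N)<qN$. Apply Lemma 3.4 to the compacta $Z_j^N$, $j\ge i$, and restrict to $(Q_j\times\{0\})^N$. This gives $j$ with $w(h_{ji}^N)\le s$.

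Thus $h_{ji}^N$ carries a map into $R=(Q_i^N)^{(s)}$. The straight-line homotopy is a homotopy of maps of diagrams over $P^N$, because the preimages in $Q_i^N$ of cells of $P^N$ are subcomplexes. Hence $(h_{ji}^N)^*$ factors through $\Gamma(R;T_r^{\boxtimes N})$. By (Γ1) this spectrum is $(-s)$-connective, so its $k$-homology vanishes in degree $-qN$.

By (Γ3), the $N$-th external power of $h_{ji}^*y_i$ is therefore zero in $k_*\big(\Gamma(Q_j;T_r)^{\otimes N}\big)$. Tensor powers of a nonzero vector over a graded field are nonzero. So the Künneth isomorphism shows that $h_{ji}^*y_i$ maps to zero in $K(n)$-homology. This means that a power of $v$ kills it. The same then holds for $y$ and for $o$.

*Step 3.* Choose $l$ with $v^lo=0$, and use Step 1 to write $o=v^lz$. By bilinearity,
$$o\cdot o=o\cdot(v^lz)=(v^lo)\cdot z=0.$$
By Lemma 4.3, $o_{2r+1}(f)$ has zero image in $k$-homology. Since $f$ was arbitrary, Lemma 4.2 gives $\dim_kK\le2r+1$.

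Finally, $v:k^{q+|v|}(K,A)\to k^q(K,A)$ is onto for all $q>r$, because $H^q(K,A;\mathbb F_p)=0$. Iterating gives $k^q(K,A)=0$ for all $q>r$. ∎

**Proposition 6.2.** *Suppose $r=\dim_{\mathbb Z}K<\infty$, and $\dim_{k(n)}K<\infty$ for all $p$ and $n$. Then $\dim_{MU}K=r$.*

*Proof.* By (2.2) it suffices to prove $\dim_{MU}K\le r$. Fix a closed set $A$ and put $\mathbb D=\mathbb D(K,A)$. Then $H\mathbb Z\otimes\mathbb D$ is $(-r)$-connective.

For $a\ge0$ put $\mathbb D_a=(\tau_{\le a}\mathbb S)\otimes\mathbb D$, and let $\mathbb D'=\lim_a\mathbb D_a$. The fibre of $\mathbb D_a\to\mathbb D_{a-1}$ is $\Sigma^aH(\pi_a\mathbb S)\otimes\mathbb D$, which is $(a-r)$-connective. Hence $\mathbb D'$ is $(-r)$-connective, and the fibre of $\mathbb D'\to\mathbb D_a$ is $(a-r)$-connective.

The fibre of $H\mathbb Z\otimes\mathbb D\to H\mathbb Z\otimes\mathbb D_a$ is $(\tau_{>a}\mathbb S)\otimes H\mathbb Z\otimes\mathbb D$, which is also $(a-r)$-connective. Letting $a\to\infty$, we see that
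$$\Phi=\mathrm{fib}(\mathbb D\to\mathbb D')$$
is $H\mathbb Z$-acyclic. It is then also acyclic for $H\mathbb Q$ and $H\mathbb F_p$.

The spectrum $k(n)\otimes\Phi$ is bounded below, since $k(n)\otimes\mathbb D$ and $k(n)\otimes\mathbb D'$ are. The element $v$ has positive degree and acts invertibly on it, since $H\mathbb F_p\otimes\Phi=0$. Therefore $k(n)\otimes\Phi=0$, and so $K(n)\otimes\Phi=0$.

By (Q3), $BP\langle i\rangle\otimes\Phi=0$ for every $i$. Thus $BP\langle i\rangle\otimes\mathbb D\simeq BP\langle i\rangle\otimes\mathbb D'$ is $(-r)$-connective. In other words,
$$BP\langle i\rangle^q(K,A)=0\qquad\text{for all } i\text{ and all }q>r.\tag{6.1}$$

Now let $q>r$, and represent a class in $BP^q(K,A)$ on one of the polyhedral pairs $(X_j,A_j)$ approximating $(K,A)$. The connectivities of the factors in Wilson's splitting (Q4) tend to infinity. So only finitely many components of this representative are nonzero. By (6.1), each of them vanishes on some later pair. Hence $BP^q(K,A)=0$.

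By Quillen's splitting and (2.1), $MU^q(K,A)_{(p)}$ is a sum of groups $BP^{q'}(K,A)$ with $q'\ge q$, so it is zero. This holds for every $p$, and therefore $MU^q(K,A)=0$. ∎

## 7. Proof of Theorem A

Lemma 3.3, (Q1), and Propositions 6.1 and 6.2 show that, for every compactum $X$,
$$\mu(X)<\infty\ \Longrightarrow\ \dim_{MU}X=\dim_{\mathbb Z}X<\infty.\tag{7.1}$$
This proves part 1.

Suppose $m<\infty$. By Proposition 5.4, $\mu(K)<\infty$. The $n$-th power of the shift on $K^{\mathbb Z}$ is the full shift over $K^n$. So $\mu(K^n)=n\mu(K)<\infty$ by [LW, Proposition 2.7]. Applying Proposition 5.4, (7.1) and (Q1) to $K^n$ gives
$$n\mu(K)\le\dim_{MU}K^n=\dim_{\mathbb Z}K^n\le n\,d(K)+1.$$
Hence $\mu(K)\le d(K)$, and Lemma 3.3 gives equality.

Also $m=\dim_{\mathbb Z}K$ equals $d(K)$ or $d(K)+1$, and $\dim_{MU}K^2=\dim_{\mathbb Z}K^2$. If $m=d(K)$, then (Q1) gives $2m=d(K^2)\le\dim_{\mathbb Z}K^2\le2m$.

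If $m=d(K)+1$, then $\dim_{\mathbb Z}K^2\le2d(K)+1=2m-1$. For the reverse inequality, choose $A$ with $G=H^m(K,A;\mathbb Z)\ne0$. If $G$ is torsion-free then $G\otimes G\neq0$; otherwise $\mathrm{Tor}(G,G)\ne0$. By the Künneth formula, $(K,A)^2$ has nonzero cohomology in degree $2m$ or $2m-1$. This proves part 2.

For part 3, let $s$ be the stated supremum. If $\mu(K)<\infty$, then Proposition 6.1 and parts 1 and 2 give $s=d(K)=\mu(K)$. If $s<\infty$, then (Q1) and Propositions 6.2 and 5.4 give $\mu(K)<\infty$. So $s=\mu(K)$ in all cases. ∎

## 8. Proof of Theorem B

We construct an infinite-dimensional compactum of finite stable cohomotopy dimension.

**Theorem 8.1.** *There is a compactum $K$ with $\dim K=\infty$, $\dim_{\mathbb S}K\le2$ and $d(K)\le1$.*

Let $M$ be a compact polyhedron homotopy equivalent to the Moore space $S^4\cup_2e^5$. It is 3-connected and not contractible. All its homotopy groups are finite, by Serre's theorem.

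Call a connected space $L$ of CW type *negligible* if $\mathrm{Map}_*(L,M)$ is weakly contractible. Equivalently, the inclusion of constant maps $M\to\mathrm{Map}(L,M)$ is a weak equivalence.

The total space of a fibration is the homotopy colimit of its fibres over the base. This gives Zabrodsky's lemma:

**(Z)** *If $V\to Y$ is a fibration of spaces of CW type with negligible fibres, then $\mathrm{Map}(Y,M)\to\mathrm{Map}(V,M)$ is a weak equivalence.*

In particular, a connected space $Y$ is negligible if $\Omega Y$ is. Also, a fibration with negligible base and fibre has negligible total space.

**Lemma 8.2** (compare [Mc]). *The Eilenberg–Mac Lane spaces $K(F,q)$, for $F$ a prime field and $q\ge1$, are negligible. So are the spaces $\Omega^\infty\Sigma^q\mathbb S$ for $q\ge2$.*

*Proof.* The spaces $K(\mathbb F_p,1)$ and $K(\mathbb Q/\mathbb Z,1)$ are negligible by (Q6). The space $K(\mathbb Q,1)$ has zero reduced cohomology with constant finite coefficients, so it is negligible by obstruction theory. Delooping handles all $K(F,q)$. The fibration
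$$K(\mathbb Q/\mathbb Z,1)\to K(\mathbb Z,2)\to K(\mathbb Q,2)$$
then shows that $K(\mathbb Z,2)$ is negligible.

The space $B\Sigma_\infty$ is negligible by (Q6). Since $M$ is simply connected, homology equivalences induce weak equivalences on $\mathrm{Map}_*(-,M)$. So $\Omega^\infty\tau_{\ge1}\mathbb S$ is negligible by (Q7), and hence so is its double delooping. The fibration
$$\Omega^\infty\Sigma^2\tau_{\ge1}\mathbb S\to\Omega^\infty\Sigma^2\mathbb S\to K(\mathbb Z,2)$$
settles the case $q=2$. Delooping settles $q>2$. ∎

Let $\mathcal B$ consist of countable pointed CW models of the following spaces:

- $K(F,q)$, for prime fields $F$ and $q\ge2$;
- $\Omega^\infty\Sigma^q\mathbb S$, for $q\ge3$.

This is a countable family of connected spaces, and $\Omega B$ is negligible for each $B\in\mathcal B$. Call a map *essential* if it is not nullhomotopic.

**Lemma 8.3.** *Let $X$ be a compact connected polyhedron, $\varphi:X\to M$ an essential map, and $A\subset X$ a closed set. Let $B\in\mathcal B$, and let $u:X\to B$ send a neighbourhood of $A$ to $*$. Then there are a compact connected polyhedron $X'$ and a map $\rho:X'\to X$ such that $\varphi\rho$ is essential and $u\rho$ is homotopic to $*$ relative to $\rho^{-1}(A)$.*

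*Proof.* After a fine subdivision, write $X=Y\cup Z$ as a union of subcomplexes with $u(Y)\subset\{*\}$ and $Z\cap A=\emptyset$. Put
$$V=\{(z,\gamma): z\in Z,\ \gamma\text{ a path in }B\text{ from }u(z)\text{ to }*\}.$$
The projection $V\to Z$ is a fibration with fibre $\Omega B$. Constant paths give a section over $Y\cap Z$.

Let $V'$ be the double mapping cylinder of $V\leftarrow Y\cap Z\to Y$, where the left map is this section. Let $\rho':V'\to X$ be the natural map. Then $V'$ is connected and has the homotopy type of a countable CW complex.

The paths $\gamma$ define a nullhomotopy of $u\rho'$ on $V$. It extends by the stationary homotopy over the cylinder and over $Y$. Since $A\cap Z=\emptyset$, this nullhomotopy is stationary on $\rho'^{-1}(A)$.

By (Z), there are weak equivalences
$$\mathrm{Map}(X,M)\simeq\mathrm{Map}(Z,M)\times^h_{\mathrm{Map}(Y\cap Z,M)}\mathrm{Map}(Y,M)\simeq\mathrm{Map}(V',M),$$
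whose composite is induced by $\rho'$. So $\varphi\rho'$ is essential.

Choose a homotopy equivalence $W\to V'$ from a countable simplicial complex. Exhaust $W$ by finite connected subcomplexes $W_1\subset W_2\subset\cdots$ with a common base point. The groups $[\Sigma W_l,M]_*$ are finite, so their $\lim^1$ is trivial. By Milnor's sequence, the essential map $W\to M$ is essential on some $W_l$. Here free and pointed homotopy classes agree because $M$ is simply connected.

Take $X'=W_l$, and let $\rho$ be the composite $W_l\to V'\to X$. ∎

*Proof of Theorem 8.1.* We construct a sequence of compact connected polyhedra
$$M=X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots$$
in which every composite $X_j\to M$ is essential.

Once $X_i$ has been constructed and triangulated, we list its *tasks*. A task consists of:

- subcomplexes $A_0\subset A_1$ of an iterated barycentric subdivision of $X_i$, with $A_1$ a neighbourhood of $A_0$;
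- a space $B\in\mathcal B$;
- a map $u:(X_i,A_1)\to(B,*)$, one being chosen from each homotopy class.

Each $X_i$ has countably many tasks. Using a diagonal enumeration, schedule them so that every task of every $X_i$ is treated at some step $j\ge i$. At that step, apply Lemma 8.3 to the map $X_j\to M$ and to the pullbacks of $A_0$ and $u$ to $X_j$. This defines $X_{j+1}\to X_j$.

Let $K=\varprojlim X_j$, with projections $\rho_i:K\to X_i$. The map $\rho_0:K\to M$ is essential, since a nullhomotopy would already exist on some $X_j$.

Let $A\subset K$ be closed and let $B\in\mathcal B$. By continuity, any map $(K,A)\to(B,*)$ is homotopic to $u\rho_i$ for some $i$ and some $u:(X_i,\rho_i(A))\to(B,*)$. Compose $u$ with a self-map of $B$ that is homotopic to the identity relative to $*$ and collapses a neighbourhood of $*$. We may then assume $u=*$ near $\rho_i(A)$.

In a fine subdivision, choose subcomplexes $A_0\subset A_1$ as above, with $\rho_i(A)\subset A_0$ and $u(A_1)\subset\{*\}$. Up to homotopy of pairs, these data form a task. So $u\rho_i$ is nullhomotopic relative to $A$.

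Thus $H^q(K,A;F)=0$ for $q\ge2$ and all prime fields $F$, and $\mathbb S^q(K,A)=0$ for $q\ge3$. That is, $d(K)\le1$ and $\dim_{\mathbb S}K\le2$.

If $K$ were finite-dimensional, (Q1) would give $\dim K=\dim_{\mathbb Z}K\le2$. Then $\rho_0$ would factor up to homotopy through a complex of dimension at most 2. Since $M$ is 3-connected, $\rho_0$ would be nullhomotopic, a contradiction. ∎

*Proof of Theorem B.* Take $K$ from Theorem 8.1 and let $K_e=K\sqcup[0,1]^e$. This compactum is infinite-dimensional and has $d(K_e)=e$. By (2.2), $\dim_{MU}K_e\le\max(2,e)<\infty$. Theorem A gives $\mu(K_e)=e$. ∎
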